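# Single-Step Deflation for Eigenvalue Optimization: The Optimal Number of Matrix-Vector Products

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to logarithmic factors, how many matrix-vector products are needed to minimize the largest eigenvalue of a convex combination of symmetric matrices, a standard form of semidefinite programming. The best previous bound known to us with polylogarithmic dependence on the dimensions is $\tilde O(\epsilon^{-5/2})$ for accuracy $\epsilon$. We give a randomized method that needs $\tilde O(\epsilon^{-3/2})$ products, and we prove that every randomized method needs $\Omega(\epsilon^{-3/2})$. The method reduces the variance of its gradient estimates with low-rank approximations, but never computes these to a prescribed accuracy. Following an idea from single-forward-step projective splitting, it gives each approximation one warm-started step per iteration. A descent lemma for the nuclear norm shows that this step pays for the variance that remains. The lower bound reduces the problem to estimating a block of an inverse Wishart matrix.

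## 1 Introduction

### 1.1 Problem Statement

Let $A_1,\ldots,A_m\in\mathbb R^{n\times n}$ be symmetric with spectral norms at most $1$, and let $\Delta$ be the unit simplex in $\mathbb R^m$. Consider the *eigenvalue minimization problem*

$$\phi^*=\min_{y\in\Delta}\phi(y),\qquad \phi(y)\triangleq\lambda_{\max}(A(y)),\qquad A(y)\triangleq\sum_{i=1}^m y_iA_i. \tag{1}$$

By the minimax theorem, $\phi^*$ is also the value of the semidefinite program

$$\max_{X\succeq0,\ \operatorname{tr}X=1}\psi(X),\qquad \psi(X)\triangleq\min_i\langle A_i,X\rangle. \tag{2}$$

A *query* submits a vector $v$ and receives $A_1v,\ldots,A_mv$. We ask how many queries are needed to find $y\in\Delta$ with $\phi(y)\le\phi^*+\epsilon$, when the count may depend only polylogarithmically on $m$ and $n$.

### 1.2 Background

Mirror-prox [18] and smoothing [19] solve (1) in $\tilde O(\epsilon^{-1})$ iterations, each requiring a full matrix exponential. For large $n$, one instead applies the exponential to random vectors [3], at a cost of $\tilde O(\epsilon^{-1/2})$ queries per vector. Randomized mirror-prox [4] and the rank-one sketch of Carmon, Duchi, Sidford, and Tian [7] both use $\tilde O(\epsilon^{-2})$ such vectors; see also [2]. The resulting $\tilde O(\epsilon^{-5/2})$ is the best bound that we know in the literature. Lower bounds are available for related tasks, including eigenvector computation [22] and ordinary matrix games under a weaker oracle [14]; see [13] for upper bounds in the latter setting. These results leave the optimal exponent for (1) undetermined.

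The factor $\epsilon^{-2}$ comes from Monte Carlo averaging. For a single trace, the Hutch++ estimator [16] improves on such averaging by *deflation*: it computes a low-rank approximation and samples only the remainder. A variance count suggests that running Hutch++ afresh at each iteration would lead to $\tilde O(\epsilon^{-2})$ queries. The main expense is then the low-rank approximation subproblem, which is solved from the beginning every time.

Johnstone and Eckstein [11] removed a comparable expense from projective splitting. They replace each resolvent subproblem by one forward-backward step started at its previous output. Such a step need not satisfy the usual error criterion. Their analysis instead shows that it improves a merit function by a multiple of the squared residual, while changes in the subproblem are charged to the motion of the outer iterate. Can a single warm-started step also replace the low-rank subproblem in eigenvalue optimization?

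We show that it can, and that the result is optimal. Theorem 1 solves (1) with $\tilde O(\epsilon^{-3/2})$ queries, and Theorem 2 proves a lower bound of $\Omega(\epsilon^{-3/2})$. Lemma 5 is our counterpart of the ascent lemma in [11].

Several other ingredients have precedents. The rank-one correction is a step of the randomized range finder [10]. Estimating differences of successive matrices is the basis of dynamic trace estimation [9], and a binary tree of differences appears in [24]. Our outer iteration combines optimism [20] with averaging, as in [12]. It applies the snapshot coupling of Katyusha [1] at all dyadic time scales at once. The lower bound starts from the Wishart reduction of [6].

### 1.3 The Semidefinite Programming Context

Suppose one must decide whether some $X\succeq0$ of unit trace satisfies $\langle B_i,X\rangle\ge b_i$ for all $i$, or whether every such $X$ violates a constraint by more than $\epsilon$. If $\|B_i-b_iI\|\le\rho$, it suffices to estimate $\phi^*$ for $A_i=(B_i-b_iI)/\rho$. Our method does so with $\tilde O((\rho/\epsilon)^{3/2})$ queries.

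The method uses a query only to form a vector $A(y)v$ or $(u^\top A_iv)_{i=1}^m$. Either takes $O(\mathsf S)$ operations, where $\mathsf S$ is $m+n$ plus the total number of nonzeros in the $A_i$. The method also finds a near-optimal point of (2), represented implicitly as an average of normalized matrix exponentials.

### 1.4 Notation and a Simplifying Assumption

We write $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_*$ for the spectral, Frobenius, and nuclear norms. We set $\langle B,X\rangle=\operatorname{tr}B^\top X$ and $\mathcal A^*X=(\langle A_i,X\rangle)_{i=1}^m$, so that $\|\mathcal A^*X\|_\infty\le\|X\|_*$. The letter $C$ denotes universal constants, and $\tilde O$ hides powers of $\log(mn/\epsilon)$. We take $n\ge2$ and $0<\epsilon\le1$, and we assume exact arithmetic.

## 2 Smoothing and Deflation

For $\mu>0$, define

$$f(y)=\mu\log\operatorname{tr}e^{A(y)/\mu},\qquad \Gamma(y)=\frac{e^{A(y)/\mu}}{\operatorname{tr}e^{A(y)/\mu}}.$$

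Then $\nabla f(y)=\mathcal A^*\Gamma(y)$. We need the following standard properties.

**Lemma 1.** *For all $y,y'\in\Delta$, we have $\phi(y)\le f(y)\le\phi(y)+\mu\log n$, and*

$$\langle\nabla f(y),y\rangle\ge f(y)-\mu\log n, \tag{3}$$

$$\langle\nabla f(y),y-y'\rangle\ge f(y)-f(y')+\frac\mu2\|\Gamma(y)-\Gamma(y')\|_*^2. \tag{4}$$

*Proof.* The first claim is immediate. Write $\Gamma=\Gamma(y)$ and $\Gamma'=\Gamma(y')$. Then $f(y)-\langle\nabla f(y),y\rangle=-\mu\operatorname{tr}\Gamma\log\Gamma\le\mu\log n$. Also,

$$f(y')-f(y)-\langle\nabla f(y),y'-y\rangle=\mu\operatorname{tr}\Gamma(\log\Gamma-\log\Gamma').$$

The quantum Pinsker inequality [23, Ch. 5] states that the last trace is at least $\frac12\|\Gamma-\Gamma'\|_*^2$. ∎

### 2.1 The New Procedure

Suppose we can multiply by a symmetric matrix $D$ and hold a low-rank approximation $L$, with residual $E=D-L$. We draw $\omega\sim\mathcal N(0,I)$ and compute

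$$\hat D=L+(E\omega)\omega^\top,\qquad u=\frac{E\omega}{\|E\omega\|},\qquad L^+=L+u(E^\top u)^\top, \tag{5}$$

with $u=0$ if $E\omega=0$. This takes two products with $D$. The matrix $\hat D$ is an unbiased estimate of $D$, and $L^+$ is the starting point for the next call.

A particular $\hat D$ may be very noisy. However, Lemma 5 will show that a large variance forces a large expected decrease in $\|E\|_*^2$.

### 2.2 A Connection with Hutch++

Suppose (5) is applied $k$ times to a fixed $D$, starting at $L=0$. The conditional variance of $\operatorname{tr}\hat D$ is at most $2\|E\|_F^2$. By Lemma 5, the expectations of these variances sum to at most $12\|D\|_*^2$, whatever the value of $k$. The average of the $k$ traces therefore has standard deviation $O(\|D\|_*/k)$, which is the rate of Hutch++.

In our application the target $\Gamma(y)$ moves. We express it as a sum of logarithmically many differences, each of which stays fixed for some time. The total variance contributed by a difference is then of the order of its squared nuclear norm. The outer iteration is designed so that the last term in (4) pays for this quantity.

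## 3 The Algorithm

### 3.1 Preliminary Results

We first record how to multiply by an approximate, unknown multiple of $\Gamma(y)$.

**Lemma 2.** *Let $y\in\Delta$, $\mu\le1$, and $N\ge2$. With $O(\mu^{-1/2}\log(nN))$ queries, one can specify a random matrix $M\succ0$ such that*

$$\|M/\operatorname{tr}M-\Gamma(y)\|_*\le1/N$$

*with probability at least $1-N^{-2}$. Each product with $M$ costs $O(\mu^{-1/2}\log(nN))$ queries.*

*Proof.* For a positive semidefinite matrix, $k$ Lanczos steps from a random start give a lower estimate of the largest eigenvalue. Its relative error exceeds $\alpha$ with probability at most $1.648\sqrt n\,e^{-\sqrt\alpha(2k-1)}$ [15]. Applied to $A(y)+I$, this yields $\hat\lambda\le\phi(y)\le\hat\lambda+\mu$ with the stated cost and probability.

On this event, $B=((\hat\lambda+\mu)I-A(y))/(2\mu)$ has spectrum in $[0,2/\mu]$, and $\operatorname{tr}e^{-2B}\ge1/e$. Let $\delta=1/(22nN)$. By [21, Thm. 4.1], some polynomial $q$ of degree

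$$O\Big(\sqrt{\max\{1/\mu,\log(1/\delta)\}\log(1/\delta)}\Big)$$

approximates $e^{-x}$ within $\delta$ on that interval. Set $M=q(B)^2+\delta I$. Then $\|M-e^{-2B}\|_*\le4n\delta$. After normalizing traces, the error is at most $8en\delta\le1/N$. ∎

### 3.2 Abstract One-Step Update

**Definition 1.** We write $(\hat D,L^+)=\mathcal F(L;D)$ for the calculation (5). Every call uses a new independent vector $\omega$.

For an integer $k\ge1$, let $2^{\ell(k)}$ be the largest power of $2$ dividing $k$. Define

$$p(k)=k-2^{\ell(k)},\qquad \mathcal C(k)=\{k,p(k),p(p(k)),\ldots\}\setminus\{0\},$$

where the list stops on reaching $0$. Thus $s\in\mathcal C(k)$ exactly when $s\le k<s+2^{\ell(s)}$. If $k\le2^J$ and $J\ge1$, then $|\mathcal C(k)|\le J$. Any sequence with $Y_0=0$ satisfies

$$Y_k=\sum_{s\in\mathcal C(k)}(Y_s-Y_{p(s)}). \tag{6}$$

### 3.3 Algorithm Definition

**Algorithm 1: Eigenvalue minimization with single-step deflation.** Choose any $\bar y\in\Delta$ and set $\delta=2$. While $\delta>\epsilon$, set

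$$(\bar y,\bar X,\bar v)\leftarrow\texttt{stage}\big(\bar y,\ \delta/(8\log n)\big),\qquad\delta\leftarrow\delta/2.$$

Return the last triple.

**Algorithm 2: $\texttt{stage}(y^0,\mu)$.** Choose $w,J,N,b$ as in (7) below, and set $g^0=0$ and $Y_0=0$. For $k=1,\ldots,N$:

1. Let $z^k\in\Delta$ satisfy $z_i^k\propto\exp\big(-g_i^{k-1}-\sum_{s<k}g_i^s\big)$.
2. Set
$$y^k=\frac{z^k+w\sum_{j=0}^{\ell(k)}y^{k-2^j}}{1+w(\ell(k)+1)}.$$
3. Obtain $M_k$ from Lemma 2 at $y^k$.
4. Let $\Omega_k$ be the average of $\omega\omega^\top$ over $b$ new standard Gaussian vectors. Set
$$Y_k=\frac{M_k}{\langle M_k,\Omega_k\rangle}\times\begin{cases}1,&p(k)=0,\\ \langle Y_{p(k)},\Omega_k\rangle,&p(k)>0.\end{cases}$$
5. Set $D_k=Y_k-Y_{p(k)}$ and $L_k=0$.
6. For each $s\in\mathcal C(k)$, update $(\hat D_s,L_s)\leftarrow\mathcal F(L_s;D_s)$.
7. Set $\hat Y_k=\sum_{s\in\mathcal C(k)}\hat D_s$. Let $g^k$ be $\mathcal A^*\hat Y_k/\operatorname{tr}\hat Y_k$ with entries clipped to $[-2,2]$, or $0$ if the denominator vanishes.

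Return

$$\bar y=\frac1N\sum_{k=1}^Ny^k,\qquad\bar X=\frac1N\sum_{k=1}^N\Gamma(y^k),\qquad\bar v=\min_i\frac1N\sum_{k=1}^Ng_i^k.$$

No dense $n\times n$ matrix is formed. Each $Y_k$ is stored as a polynomial in $A(y^k)$, each $L_s$ as a list of rank-one terms, and $\bar X$ as the list of points $y^k$. The quantities $\mathcal A^*L_s$ and $\operatorname{tr}L_s$ are updated whenever a term is added.

Step 4 is needed because computing $\operatorname{tr}M_k$ accurately would be too expensive. It makes the scale of $Y_k$ agree with that of $Y_{p(k)}$ well enough to keep $D_k$ small. Step 7 corrects the remaining error in scale.

### 3.4 Algorithm Parameters

Let $C_0\ge1$ be the universal constant in Lemma 8. We set

$$w=\frac{2C_0\log^2(2m)}\mu,\qquad N=2^J,\qquad b=(64J^2)^2, \tag{7}$$

where $J$ is the smallest positive integer with $2^J\ge8w(J+1)$. The constant in Lemma 8 does not depend on $w$, so this choice is not circular.

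## 4 Main Proof

Until Theorem 1, we study one stage with $y^0$ fixed. Write $\Gamma_k=\Gamma(y^k)$ and $\xi^k=g^k-\nabla f(y^k)$. The central quantity is the squared motion over all dyadic intervals,

$$V\triangleq\sum_{k=1}^N\sum_{j=0}^{\ell(k)}\|\Gamma_k-\Gamma_{k-2^j}\|_*^2.$$

We first bound the effect of all sampling errors in terms of $\mathbb EV$. We then show that step 2 supplies a negative multiple of $V$ that cancels this bound.

### 4.1 Some Basic Results

**Lemma 3.** *Let $\omega$ be a standard Gaussian vector, and let $e_i=\omega^\top B_i\omega-\operatorname{tr}B_i$, where $\|B_i\|_F\le\sigma$ for $i=0,\ldots,m$. Then*

$$\mathbb P(|e_i|>4\sigma x)\le3e^{-x}\quad(x\ge0),\qquad\mathbb E\max_ie_i^2\le C\sigma^2\log^2(2m).$$

*Proof.* Assume $\sigma>0$. Replace $B_i$ by its symmetric part and diagonalize it. For $|t|\le1/4$,

$$\mathbb Ee^{t(\omega_1^2-1)}=e^{-t}(1-2t)^{-1/2}\le e^{2t^2}.$$

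Hence $\mathbb Ee^{\pm e_i/(4\sigma)}\le e^{1/8}$, and Markov's inequality gives the first claim. The second follows by integrating the union bound. ∎

**Lemma 4.** *The vectors in step 1 satisfy*

$$\sum_k\langle g^k,z^k\rangle-\min_i\sum_kg_i^k\le\log m+\frac12\sum_k\|g^k-g^{k-1}\|_\infty^2. \tag{8}$$

*Moreover, bounded martingale differences $\eta^k\in\mathbb R^m$ satisfy*

$$\mathbb E\Big\|\sum_k\eta^k\Big\|_\infty\le\log(2m)+\frac12\sum_k\mathbb E\|\eta^k\|_\infty^2. \tag{9}$$

*Proof.* The function $\Phi(x)=\log\sum_ie^{-x_i}$ is convex, and its second derivative in direction $h$ is at most $\|h\|_\infty^2$. Let $G^k=\sum_{s\le k}g^s$ and $P=G^{k-1}+g^{k-1}$, so that $\nabla\Phi(P)=-z^k$. Then

$$\Phi(G^k)\le\Phi(P)-\langle z^k,g^k-g^{k-1}\rangle+\tfrac12\|g^k-g^{k-1}\|_\infty^2,$$

while convexity gives $\Phi(P)\le\Phi(G^{k-1})-\langle z^k,g^{k-1}\rangle$. Add these inequalities and sum over $k$. Since $\Phi(0)=\log m$ and $\Phi(G^N)\ge-\min_iG_i^N$, we obtain (8).

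For (9), apply the same second-order bound in $\mathbb R^{2m}$ to the partial sums of $(\eta^k,-\eta^k)$. The linear terms have mean zero. ∎

### 4.2 A Descent Result

The next lemma is the reason that one step per iteration suffices.

**Lemma 5.** *Let $(\hat D,L^+)=\mathcal F(L;D)$, $E=D-L$, and $E^+=D-L^+$. Then $\mathbb E\hat D=D$ and*

$$\mathbb E\|E^+\|_*^2\le\|E\|_*^2-\frac16\|E\|_F^2. \tag{10}$$

*Proof.* Unbiasedness follows from $\mathbb E\omega\omega^\top=I$. For (10), assume $E\ne0$ and take a singular value decomposition $E=\sum_i\sigma_ia_ib_i^\top$. Since $E^+=(I-uu^\top)E$, the triangle inequality gives

$$\|E^+\|_*\le\sum_i\sigma_i\sqrt{1-\langle u,a_i\rangle^2}\le\|E\|_*-\frac12\sum_i\sigma_i\langle u,a_i\rangle^2. \tag{11}$$

The variables $\omega_i=\langle b_i,\omega\rangle$ are independent standard Gaussians. With $Q=\sum_j\sigma_j^2\omega_j^2$, we have $\langle u,a_i\rangle^2=\sigma_i^2\omega_i^2/Q$. By the Cauchy-Schwarz inequality,

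$$\mathbb E\frac{\omega_i^2}Q\ge\frac{(\mathbb E\omega_i^2)^2}{\mathbb E[\omega_i^2Q]}=\frac1{\|E\|_F^2+2\sigma_i^2}\ge\frac1{3\|E\|_F^2}.$$

Substituting into (11) and using $(\sum_i\sigma_i^2)^2\le\sum_i\sigma_i\sum_i\sigma_i^3$ yields

$$\mathbb E\|E^+\|_*\le\|E\|_*-\frac{\sum_i\sigma_i^3}{6\|E\|_F^2}\le\|E\|_*-\frac{\|E\|_F^2}{6\|E\|_*}.$$

Finally, (11) implies $\|E^+\|_*^2\le\|E\|_*\|E^+\|_*$, and (10) follows. ∎

### 4.3 Boundedness Results and their Consequences

Set $X_k=M_k/\operatorname{tr}M_k$, $c_k=\operatorname{tr}Y_k$, and $\kappa=1/(8J)$, so that $Y_k=c_kX_k$. Let $\mathcal G_k$ be the event that, for every $1\le s\le k$,

$$\|X_s-\Gamma_s\|_*\le1/N,\qquad|\langle X_s,\Omega_s\rangle-1|\le\kappa,$$

and, whenever $p(s)>0$,

$$|\langle X_{p(s)}-X_s,\Omega_s\rangle|\le\kappa\|X_{p(s)}-X_s\|_*.$$

We write $\mathbb E_k$ for expectation conditional on everything before step 6 of iteration $k$. This information determines $z^k$ and $\mathcal G_k$.

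**Lemma 6.** *We have $\mathbb P(\mathcal G_N)\ge1-7/N$. On $\mathcal G_k$, we have $1/2\le c_k\le2$. Furthermore,*

$$\sum_{k=1}^N\mathbf 1_{\mathcal G_k}\|D_k\|_*^2\le C(J+V). \tag{12}$$

*Proof.* If $B$ is determined before $\Omega_s$ is drawn, then $\langle B,\Omega_s\rangle$ is a Gaussian quadratic form with mean $\operatorname{tr}B$. Its block-diagonal matrix has Frobenius norm at most $\|B\|_*/\sqrt b$. Lemma 3 with $x=2J$ shows that the deviation exceeds $\kappa\|B\|_*$ with probability at most $3/N^2$. Lemma 2 and a union bound give the first claim.

Now suppose $\mathcal G_k$ holds, and let $s\le k$ and $p=p(s)$. If $p=0$, then $|c_s-1|\le2\kappa$. Otherwise,

$$\left|\frac{c_s}{c_p}-1\right|=\frac{|\langle X_p-X_s,\Omega_s\rangle|}{\langle X_s,\Omega_s\rangle}\le2\kappa\|X_p-X_s\|_*\le\frac1{2J}. \tag{13}$$

Thus $c_s$ is a product of at most $J$ factors in $[1-\frac1{2J},1+\frac1{2J}]$, so it lies in $[1/2,2]$.

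If $p=p(k)>0$, then (13) gives

$$\|D_k\|_*\le c_p\|X_k-X_p\|_*+|c_k-c_p|\le3\|X_k-X_p\|_*\le3\|\Gamma_k-\Gamma_p\|_*+6/N.$$

The square of $\|\Gamma_k-\Gamma_p\|_*$ is the term $j=\ell(k)$ in $V$. There are $J+1$ indices with $p(k)=0$, and each has $\|D_k\|_*\le2$. Summing proves (12). ∎

The division in step 7 introduces a bias $\beta^k\triangleq\mathbb E_k\xi^k$. It is of second order, so we can bound it together with the variance.

**Lemma 7.** *We have*

$$\sum_{k=1}^N\mathbb E\big[\|\xi^k\|_\infty^2+\|\beta^k\|_\infty\big]\le C\log^2(2m)\,(J+\mathbb EV).$$

*Proof.* Let $E_s^k$ be the residual $D_s-L_s$ just before step 6 of iteration $k$. Define

$$e=\mathcal A^*(\hat Y_k-Y_k),\qquad e_0=\operatorname{tr}(\hat Y_k-Y_k),\qquad\zeta_k=\max\{\|e\|_\infty,|e_0|\}.$$

With $A_0=I$, equations (5) and (6) give

$$e_i=\sum_{s\in\mathcal C(k)}\big(\omega_s^\top A_iE_s^k\omega_s-\operatorname{tr}A_iE_s^k\big),\qquad i=0,\ldots,m,$$

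where the $\omega_s$ are the independent vectors drawn in step 6. Since $\|A_iE_s^k\|_F\le\|E_s^k\|_F$, Lemma 3 implies

$$\mathbb E_k\zeta_k^2\le C\log^2(2m)\sum_{s\in\mathcal C(k)}\|E_s^k\|_F^2.$$

For fixed $s$, multiply (10) by $\mathbf 1_{\mathcal G_s}$ and telescope over the iterations with $s\in\mathcal C(k)$. Since $\mathcal G_k\subseteq\mathcal G_s$, the result is

$$\sum_{k:\,s\in\mathcal C(k)}\mathbb E\big[\mathbf 1_{\mathcal G_k}\|E_s^k\|_F^2\big]\le6\,\mathbb E\big[\mathbf 1_{\mathcal G_s}\|D_s\|_*^2\big].$$

Summing over $s$ and applying (12), we obtain

$$\sum_k\mathbb E[\mathbf 1_{\mathcal G_k}\zeta_k^2]\le C\log^2(2m)\,(J+\mathbb EV). \tag{14}$$

It remains to relate $\xi^k$ to $\zeta_k$. Work on $\mathcal G_k$, and put $h=\mathcal A^*X_k$ and $t=(e-e_0h)/c_k$. Then $\|h\|_\infty\le1$, $\|t\|_\infty\le4\zeta_k$, and $\mathbb E_kt=0$.

If $\zeta_k\le1/8$, the quotient in step 7 equals $h+(e-e_0h)/(c_k+e_0)$, with $c_k+e_0\ge3/8$. No clipping occurs, and

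$$\|g^k-h\|_\infty\le6\zeta_k,\qquad\|g^k-h-t\|_\infty\le11\zeta_k^2.$$

If $\zeta_k>1/8$, then

$$\|g^k-h\|_\infty\le3\le24\zeta_k,\qquad\|g^k-h-t\|_\infty\le28\zeta_k\le224\zeta_k^2.$$

Since $\|h-\nabla f(y^k)\|_\infty\le1/N$, on $\mathcal G_k$ we conclude that

$$\|\xi^k\|_\infty\le24\zeta_k+1/N,\qquad\|\beta^k\|_\infty\le224\,\mathbb E_k\zeta_k^2+1/N.$$

Outside $\mathcal G_k$, both norms are at most $3$, and this happens with probability at most $7/N$. The claim now follows from (14). ∎

Define the total error

$$\mathcal R\triangleq\sum_{k=1}^N\langle\nabla f(y^k),z^k\rangle-N\psi(\bar X)+N|\bar v-\psi(\bar X)|.$$

**Lemma 8.** *There is a universal constant $C_0\ge1$ such that, for every $w>0$,*

$$\mathbb E\mathcal R\le C_0\log^2(2m)\,(J+\mathbb EV).$$

*Proof.* Since $N\psi(\bar X)=\min_i\sum_k\nabla_if(y^k)$, we have $N|\bar v-\psi(\bar X)|\le\|\sum_k\xi^k\|_\infty$. Hence (8) yields

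$$\mathcal R\le\log m+\frac12\sum_k\|g^k-g^{k-1}\|_\infty^2-\sum_k\langle\xi^k,z^k\rangle+2\Big\|\sum_k\xi^k\Big\|_\infty.$$

The terms $j=0$ of $V$ give

$$\sum_k\|g^k-g^{k-1}\|_\infty^2\le4+3V+6\sum_k\|\xi^k\|_\infty^2.$$

Next, $-\mathbb E\langle\xi^k,z^k\rangle\le\mathbb E\|\beta^k\|_\infty$. Finally, (9) with $\eta^k=\xi^k-\beta^k$ gives

$$\mathbb E\Big\|\sum_k\xi^k\Big\|_\infty\le\log(2m)+\sum_k\mathbb E\big[2\|\xi^k\|_\infty^2+\|\beta^k\|_\infty\big].$$

Lemma 7 completes the proof. ∎

### 4.4 A Lyapunov-Like Recursion for the Gap

We measure the output of a stage by

$$\mathrm{err}\triangleq\phi(\bar y)-\psi(\bar X)+|\bar v-\psi(\bar X)|.$$

By weak duality, this bounds each of $\phi(\bar y)-\phi^*$, $\phi^*-\psi(\bar X)$, and $|\bar v-\phi^*|$.

**Lemma 9.** *With the parameters (7),*

$$\mathbb E\,\mathrm{err}\le\frac18\big(\phi(y^0)-\phi^*\big)+2\mu\log n.$$

*Proof.* Step 2 can be written as

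$$z^k=y^k+w\sum_{j=0}^{\ell(k)}(y^k-y^{k-2^j}).$$

Taking the inner product with $\nabla f(y^k)$ and applying (3) and (4) gives

$$\langle\nabla f(y^k),z^k\rangle\ge f(y^k)-\mu\log n+w\sum_{j=0}^{\ell(k)}\Big(f(y^k)-f(y^{k-2^j})+\frac\mu2\|\Gamma_k-\Gamma_{k-2^j}\|_*^2\Big).$$

Sum over $k$. For each $j=0,\ldots,J$, the function differences telescope over the multiples of $2^j$ to $f(y^N)-f(y^0)$. Also, $\sum_kf(y^k)\ge N\phi(\bar y)$ and $f(y^N)\ge\phi^*$. Therefore

$$N\,\mathrm{err}\le\mathcal R-\frac{w\mu}2V+N\mu\log n+w(J+1)\big(\phi(y^0)-\phi^*+\mu\log n\big).$$

By Lemma 8 and (7), the first two terms on the right have total expectation at most $w\mu J/2$. Using $w(J+1)\le N/8$, we find

$$\mathbb E\,\mathrm{err}\le\frac18\big(\phi(y^0)-\phi^*\big)+\frac\mu{16}+\frac98\mu\log n.$$

The result follows because $n\ge2$. ∎

### 4.5 Finishing the Proof

**Theorem 1.** *Algorithm 1 returns $\bar y\in\Delta$, an implicitly represented feasible point $\bar X$ of (2), and a number $\bar v$ such that*

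$$\mathbb E[\phi(\bar y)-\psi(\bar X)]\le\epsilon,\qquad\mathbb E|\bar v-\phi^*|\le\epsilon.$$

*It makes $O(\epsilon^{-3/2}\log^{10}(mn/\epsilon))$ queries and uses $\tilde O(\mathsf S\epsilon^{-3/2}+n\epsilon^{-2})$ arithmetic operations.*

*Proof.* Initially $\phi(\bar y)-\phi^*\le2=\delta$. If a stage starts with expected suboptimality at most $\delta$, then Lemma 9 gives $\mathbb E\,\mathrm{err}\le\delta/8+\delta/4\le\delta/2$. Both accuracy claims follow by induction.

A stage has $N=O(wJ)$ iterations, with $J=O(\log(mn/\epsilon))$. Each iteration makes one Lanczos run, at most $2b+4J$ products with matrices $M_s$, and at most $2J$ further queries to apply $\mathcal A^*$ to rank-one terms. The stage therefore makes

$$O\big(wJ\cdot J^4\cdot\mu^{-1/2}\log(nN)\big)=O\big(\delta^{-3/2}\log^{10}(mn/\epsilon)\big)$$

queries. At iteration $k$, the active matrices $L_s$ contain at most $\sum_{s\in\mathcal C(k)}2^{\ell(s)}=k$ rank-one terms. Products with them cost $O(nN^2)$ operations over the stage. All other work is $\tilde O(\mathsf S)$ per query. Summing the geometric series over $\delta>\epsilon$ proves the bounds. ∎

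By Markov's inequality, running the method with $\epsilon/10$ in place of $\epsilon$ gives an $\epsilon$-optimal point with probability at least $9/10$.

## 5 A Matching Lower Bound

We construct instances whose approximate solutions reveal an $r\times r$ block of the inverse of a random $d\times d$ matrix, where $r\asymp\epsilon^{-1}$ and $d\asymp\epsilon^{-3/2}$. We first show that $d/2$ products do not suffice to learn this block. Below, "with high probability" means with probability tending to $1$ as $r\to\infty$, uniformly over algorithms.

### 5.1 Some Facts about Wishart Matrices

Let $\mathcal W_p(\nu)$ be the law of $GG^\top$, where $G$ is a $p\times\nu$ standard Gaussian matrix and $\nu>p$. For $K\sim\mathcal W_p(\nu)$, we use four classical facts.

**(W1)** In any fixed orthonormal basis,

$$K=\begin{pmatrix}\chi^2&\chi\omega^\top\\ \chi\omega&\omega\omega^\top+K'\end{pmatrix},$$

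where $\chi>0$ and the variables $\chi^2\sim\chi^2_\nu$, $\omega\sim\mathcal N(0,I_{p-1})$, and $K'\sim\mathcal W_{p-1}(\nu-1)$ are independent [17, Sec. 3.2].

**(W2)** If a fixed $Q\in\mathbb R^{p\times h}$ has orthonormal columns, then $(Q^\top K^{-1}Q)^{-1}\sim\mathcal W_h(\nu-p+h)$ [17, Sec. 3.2].

**(W3)** With probability at least $1-2e^{-t^2/2}$, the square roots of the eigenvalues of $K$ lie in $[\sqrt\nu-\sqrt p-t,\ \sqrt\nu+\sqrt p+t]$ [8, Thm. II.13].

**(W4)** If $p\to\infty$ with $p/\nu\in(0,1)$ fixed, then $\frac{\nu-p}p\operatorname{tr}K^{-1}\to1$ in probability. This follows from the Marchenko-Pastur law [5] and (W3).

### 5.2 Estimating a Block of the Inverse

Let $r\ge4$ be even, $d\ge8r$, and $K\sim\mathcal W_d(d+r)$. Let $U$ consist of the first $r$ columns of $I_d$, and set $\Theta=U^\top K^{-1}U$. By (W2)–(W4), $\operatorname{tr}\Theta\to1$ in probability and, with high probability,

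$$\tfrac16I\preceq r\Theta\preceq6I. \tag{15}$$

**Lemma 10.** *After $q\le d/2$ adaptive products with $K$, one can write*

$$r\Theta=\Theta'+\Sigma^{1/2}T\Sigma^{1/2}.$$

*Here $\Theta'\succeq0$ and $\Sigma\succ0$ are determined by a record containing all the answers and the algorithm's random choices. The matrix $T$ is independent of that record and has the law of $r\Theta$. Moreover, $\mathbb E[1/\det\Sigma]\le e^{6r}$.*

*Proof.* Condition on the algorithm's random choices. Suppose the part of $\Theta$ not yet determined is $F^\top\tilde K^{-1}F$. Here $F\in\mathbb R^{p\times r}$ is known and has full column rank, and $\tilde K\sim\mathcal W_p(p+r)$ is independent of the record. Suppose also that each product with $K$ can be computed from the record and one product with $\tilde K$. Initially these statements hold with $F=U$ and $\tilde K=K$.

Normalize the next vector to be multiplied by $\tilde K$, replacing it by any unit vector if it is zero. Apply (W1) in a basis that starts with this vector, and add $(\chi,\omega)$ to the record. This determines the answer, and later products with $\tilde K$ reduce to products with $K'$. Let $a^\top$ be the first row of $F$ in this basis, and let $F_2$ contain its other rows. Block inversion gives

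$$F^\top\tilde K^{-1}F=\frac{aa^\top}{\chi^2}+F'^\top K'^{-1}F',\qquad F'=F_2-\frac{\omega a^\top}\chi.$$

After $q$ such steps, let $\Sigma=F^\top F$ for the final $F$. The decomposition follows from (W2) with $Q=F\Sigma^{-1/2}$, once we have checked that full rank is preserved.

To this end, consider the ratio $\rho=\det(F'^\top F')/\det(F^\top F)$. It is unchanged when $F$ is multiplied on the right by an invertible matrix. We may therefore assume that $F$ has orthonormal columns and $a=(\alpha,0,\ldots,0)^\top$, with $0\le\alpha\le1$. The last $r-1$ columns of $F'$ are then orthonormal and equal to those of $F_2$. The first column $x$ of $F_2$ is orthogonal to them, with $\|x\|^2=1-\alpha^2$. Hence

$$\rho=\|x-\alpha\omega'/\chi\|^2,$$

where $\omega'$ is standard Gaussian on the orthogonal complement of those $r-1$ columns. This space has dimension $\nu=p-r>4$. In particular, $\rho>0$ almost surely.

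A noncentral chi-squared variable with $\nu$ degrees of freedom and noncentrality $\lambda$ is a mixture of $\chi^2_{\nu+2P}$, where $P$ is Poisson with mean $\lambda/2$. Its reciprocal therefore has mean $I_1=\mathbb E(\nu-2+2P)^{-1}$. The Poisson identity $\mathbb E[2P\,h(P)]=\lambda\mathbb Eh(P+1)$ gives

$$1=(\nu-4)\,\mathbb E\frac1{\nu-4+2P}+\lambda I_1\ge(\nu-4+\lambda)I_1.$$

Using this bound and then the convexity of the reciprocal,

$$\mathbb E[\rho^{-1}\mid\chi]\le\frac1{1-\alpha^2+\alpha^2(\nu-4)/\chi^2}\le1-\alpha^2+\frac{\alpha^2\chi^2}{\nu-4}.$$

This also holds when $\alpha=0$. Since $\mathbb E\chi^2=p+r$ and $p\ge d/2$, conditionally on the earlier record we have

$$\mathbb E\rho^{-1}\le\frac{p+r}{p-r-4}\le1+\frac{12r}d.$$

Starting from $\det(U^\top U)=1$ and iterating $q\le d/2$ times proves the last claim. ∎

**Lemma 11.** *There is a universal $\theta_0\in(0,1)$ with the following property. Every symmetric estimate $\hat\Theta$ computed from at most $d/2$ products with $K$ satisfies $\|\hat\Theta-r\Theta\|_*>\theta_0r$ with high probability.*

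*Proof.* Both $r\Theta$ and $T$ satisfy (15) with high probability, and then Lemma 10 implies $\Sigma\preceq36I$. By Markov's inequality, $\det\Sigma\ge e^{-7r}$ with high probability. On these events, the $h=r/2$ largest eigenvalues of $\Sigma$ are all at least $s_0=e^{-14}/36$.

Let $\Lambda$ be the diagonal matrix of these eigenvalues, and let $Q$ contain corresponding orthonormal eigenvectors. Set

$$T'=Q^\top TQ,\qquad Z'=\Lambda^{-1/2}Q^\top(\hat\Theta-\Theta')Q\Lambda^{-1/2}.$$

Then $Z'$ is determined by the record and, on the events above,

$$\|T'-Z'\|_*\le\|r\Theta-\hat\Theta\|_*/s_0. \tag{16}$$

By (W2), conditionally on the record, $T'=2hW^{-1}$ with $W\sim\mathcal W_h(3h)$. Let $B=W/(3h)-I$. By (W3), $\|B\|\le2$ with high probability. By (W4), $\operatorname{tr}T'/h\to1$ in probability, and so

$$\frac1h\langle B,T'\rangle=\frac23-\frac{\operatorname{tr}T'}h\longrightarrow-\frac13.$$

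We claim that $\|T'-Z'\|_*>h/8$ with high probability. If $\|Z'\|_F>2h$, this follows from $\|T'-Z'\|_*\ge\|Z'\|_F-\operatorname{tr}T'$. Otherwise, $\langle B,Z'\rangle$ has conditional mean $0$ and variance $2\|Z'\|_F^2/(3h)\le8h/3$. Chebyshev's inequality then gives $|\langle B,T'-Z'\rangle|>h/4$ with high probability, and the claim follows from $\|B\|\le2$.

By (16), we may take $\theta_0=s_0/16$. ∎

### 5.3 Finishing the Proof

**Theorem 2.** *There is a universal $c>0$ such that, for every sufficiently small $\epsilon$, there is a distribution over instances of (1) with $n=O(\epsilon^{-3/2})$ and $m=O(\epsilon^{-2})$ having the following property. Any randomized algorithm making at most $c\epsilon^{-3/2}$ queries returns $y\in\Delta$ with $\phi(y)\le\phi^*+\epsilon$ with probability $o(1)$ as $\epsilon\to0$.*

*Proof.* Set $\theta=\theta_0/7$. Let $r$ be the largest power of $2$ not exceeding $\theta/(36\epsilon)$, and put

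$$d=\left\lfloor\sqrt{\theta r^3/8}\right\rfloor,\qquad\tau=\frac1{6r}.$$

Then $6\epsilon\le\theta\tau$ and $d\asymp\epsilon^{-3/2}$. For small $\epsilon$, we also have $d\ge8r$.

Consider the $r^2$ Kronecker products of $\log_2r$ factors chosen from

$$\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

These are orthogonal matrices, each is symmetric or antisymmetric, and distinct ones have inner product zero. The symmetric ones other than $I$ thus form a basis of the traceless symmetric matrices. Let $B_1,\ldots,B_m$ list this basis and its negatives. A traceless symmetric $Z$ has a coefficient vector of Euclidean norm $\|Z\|_F/\sqrt r\le\|Z\|$, and hence of $\ell_1$ norm at most $r\|Z\|$. The convex hull of the $B_i$ therefore contains every such $Z$ with $\|Z\|\le1/r$.

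With $K$, $U$, and $\Theta$ as in Section 5.2, define

$$H=\begin{pmatrix}0&U^\top/\sqrt{6d}\\U/\sqrt{6d}&K/d\end{pmatrix},\qquad A_i=-\frac16\big(H+B_i\oplus0\big).$$

One product with $K$ answers a query. Let $S=\Theta/6$ and $s=\operatorname{tr}S/r$. With high probability,

$$\|H\|\le5,\qquad\lambda_{\min}(K/d)\ge\frac{r^2}{16d^2}\ge\frac{3\tau}\theta,\qquad\|S\|\le\frac1r,\qquad|s/\tau-1|\le\theta. \tag{17}$$

The first two statements follow from (W3) with $t=r/(12\sqrt d)\to\infty$, using $\sqrt{d+r}-\sqrt d\ge r/(3\sqrt d)$. The last two follow from (15) and $\operatorname{tr}\Theta\to1$. Assume (17) from now on. In particular, $\|A_i\|\le1$.

The matrix $S-sI$ is traceless and has norm at most $1/r$, so it lies in the convex hull of the $B_i$. The Schur complement of the lower block in $H+S\oplus0$ is zero, so $H+S\oplus0\succeq0$. It follows that $\phi^*\le s/6$.

Suppose $\phi(y)\le\phi^*+\epsilon$, and put $Z=\sum_iy_iB_i$ and $\lambda=s+6\epsilon\le3\tau$. Then $H+Z\oplus0+\lambda I\succeq0$. By (17), $K/d+\lambda I\preceq(1+\theta)K/d$. Taking a Schur complement therefore gives

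$$P\triangleq Z+\lambda I-\frac S{1+\theta}\succeq0.$$

Since $Z$ is traceless, $\|P\|_*=\operatorname{tr}P\le r(6\epsilon+\theta s)$. Consequently,

$$\|Z+sI-S\|_*=\Big\|P-6\epsilon I-\frac\theta{1+\theta}S\Big\|_*\le2r(6\epsilon+\theta s)\le6\theta\tau r.$$

Now $S/\tau=r\Theta$, so the estimate $\hat\Theta=I+Z/\tau$ satisfies

$$\|\hat\Theta-r\Theta\|_*\le6\theta r+r|s/\tau-1|\le\theta_0r.$$

This estimate is computed from $y$ without further queries. By Lemma 11, an algorithm making at most $d/2$ queries achieves such an error with probability $o(1)$. Conditioning the distribution on (17), which has probability $1-o(1)$, completes the proof. ∎

## 6 Final Comments

Theorems 1 and 2 show that the optimal exponent for (1) is $3/2$. In the hard instances $n\asymp\epsilon^{-3/2}$, so at that dimension no method improves by more than a constant factor on reading the matrices with $n$ queries.

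The lower bound concerns finding a point $y$, and we do not claim it for estimating $\phi^*$ alone. Unlike the method of [7], Algorithm 1 does not return an explicit factorization of its solution to (2). We have not optimized the constants or logarithmic factors, and we have not tested the method numerically.
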